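\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\MI}{\mathsf I}
\newcommand{\be}{\bar e}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{\textbf{Duality of entropy numbers in $\ell_p$, $0<p<1$,\\
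for arbitrary Banach spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every operator $T$ between Banach spaces satisfies
\[
 c_p\sum_k e_k(T)^p\le\sum_k e_k(T^*)^p\le C_p\sum_k e_k(T)^p
 \qquad(0<p<1),
\]
where $e_k$ are the entropy numbers. This settles the $\ell_p$ form of
Pietsch's duality problem for $p<1$, although its termwise form is now known
to be false. The underlying geometric statement is that two symmetric convex
bodies whose relative entropy grows at most like $\varepsilon^{-\gamma}$,
$\gamma<1$, admit an intermediate ellipsoid with dimension-free covering
bounds. For the ellipsoid this range of $\gamma$ is optimal. The main step
maximizes one weighted information potential over Gaussian experiments. It
lowers the rank of an operator by a factor $R$ at a cost of only $R^\eta$.
Repeating the step brings the rank down to the size of the entropy.
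\end{abstract}

\section{Statement, conventions, and the plan of the proof}
\label{sec:statement}

Scalars are real, and $B_X$ is the closed unit ball of $X$. Let $N(K,L)$ be
the least number of translates of $L$ that cover $K$. For a bounded operator
$T:X\to Y$ and a real number $k\ge0$, put
\[
 e_k(T)=\inf\{\varepsilon>0:N(TB_X,\varepsilon B_Y)\le2^k\},
 \qquad \be_k(T)=\max\{e_k(T),e_k(T^*)\}.
\]
Thus $e_0(T)=\norm T$, and $e_0(T),e_1(T),\ldots$ is the usual sequence of
entropy numbers. The singular values of a map between Euclidean spaces are
$s_1\ge s_2\ge\cdots$. The letters $c,C$ denote positive constants, whose
permitted dependence is specified in each section.

\begin{theorem}\label{thm:main}
For each $\alpha>1$ there is $C_\alpha$ such that every bounded operator $T$
between Banach spaces satisfies
\begin{equation}\label{eq:main}
 e_{C_\alpha n}(T^*)\le C_\alpha\sup_{k\ge n}(k/n)^\alpha e_k(T)
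 \qquad(n\ge1),
\end{equation}
and the same inequality with $T$ and $T^*$ exchanged. In particular, for
$0<p<1$,
\begin{equation}\label{eq:main-lp}
 C_p^{-1}\sum_{k=0}^\infty e_k(T)^p\le\sum_{k=0}^\infty e_k(T^*)^p
 \le C_p\sum_{k=0}^\infty e_k(T)^p .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:ellipsoid}
For each $0<\gamma<1$ there is $C=C_\gamma$ with the following property.
Let $n\ge1$, and let $K,L\subset\R^d$ be symmetric convex bodies with
\begin{equation}\label{eq:growth}
 \log_2N(K,\varepsilon L)\le n\varepsilon^{-\gamma}
 \qquad(0<\varepsilon\le1).
\end{equation}
Then some centered ellipsoid $\cE$ satisfies
\begin{equation}\label{eq:ellipsoid}
 \max\{N(K,C\cE),\,N(\cE,CL),\,N(L^\circ,C\cE^\circ),\,
 N(\cE^\circ,CK^\circ)\}\le2^{Cn}.
\end{equation}
For $\gamma=1$ no such constant exists.
\end{theorem}

Pietsch's duality conjecture \cite{Pietsch} is \eqref{eq:main} with
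$\alpha=0$. It holds if one of the spaces is a Hilbert space \cite{AMS} or is
$K$-convex \cite{AMST}, and it was recently disproved in general
\cite{OpenAI}. The weaker classical question is whether the class of
operators with entropy numbers in $\ell_p$ is closed under taking adjoints;
see \cite{BPST}. A failure of the termwise inequality does not decide it.
Positive answers were given for Hilbert spaces in \cite{TJ} and under uniform
convexity in \cite{BPST}. For arbitrary spaces, duality is known at indices
comparable with the rank \cite{KM}, up to a power of the ratio of rank to
index \cite{PisierM}, and up to logarithms of the dimension \cite{EMilman}.
To our knowledge, \eqref{eq:main-lp} was not known in general for any $p$.
We do not settle the range $p\ge1$.

The strategy resembles the work of Bednorz, Martynek and Meller on Sudakov
minoration for Gaussian chaos \cite{BMM}. They charge all information
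increments of a Gaussian experiment to one weighted potential, allow an error
that depends on a dimension, and remove that error by a compression computed
at the relevant entropy. We borrow their language of experiments and potentials, but none of their theorems is
needed. Their queries adapt to the posterior, whereas our source and queries
are optimized for the operator, and the optimal experiment supplies the
compression. Three classical devices also enter. Obtaining a dual norm bound
from an extremal problem is the method of Lewis \cite{Lewis} and of Figiel
and Tomczak-Jaegermann \cite{FT}. Gaining $K$-convexity by interpolation with
a Euclidean norm is due to Pisier \cite{PisierM}. Iterated reduction of the
dimension goes back to V.~Milman \cite{VMilman}.

Section~\ref{sec:information} analyzes the experiment and decomposes
operators between $K$-convex spaces. Section~\ref{sec:model} replaces an
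arbitrary norm by a $K$-convex one. These are combined in
Section~\ref{sec:reduction} into a single rank reduction, which is iterated
in Section~\ref{sec:descent}. Section~\ref{sec:endpoint} treats $\gamma=1$.

Three standard properties of entropy numbers are needed throughout. First,
\begin{equation}\label{eq:algebra}
 e_{k+l}(S+T)\le e_k(S)+e_l(T),\qquad e_{k+l}(ST)\le e_k(S)e_l(T),
\end{equation}
and the same holds for $\be$. Second, regarding an operator as a map into a
subspace containing its range at most doubles $e_k$. Hence, in finite
dimensions, the bijection $\widetilde S:X/\ker S\to SX$ induced by $S$
satisfies
\begin{equation}\label{eq:induced}
 e_k(\widetilde S)\le2e_k(S).
\end{equation}
Third, for a map $M$ between Euclidean spaces,
\begin{equation}\label{eq:hilbert}
 e_k(M^*)=e_k(M),\qquad s_i(M)\le2e_i(M).
\end{equation}
The equality follows from the singular value decomposition. For the
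inequality, project onto the first $i$ singular directions and compare
volumes.

\section{A weighted information potential for operators}
\label{sec:information}

Let $g$ be a standard Gaussian vector. For $U:\ell_2^d\to X$ write
$\ell(U)=(\E\norm{Ug}^2)^{1/2}$. This is a norm, and
$\ell(U\Delta)\le\ell(U)\norm\Delta$ for $\Delta:\ell_2^d\to\ell_2^d$. The
Sudakov inequality and its dual form \cite{PT} (see also
\cite[Chapter 5]{PisierBook}) state that, with an absolute constant,
\begin{equation}\label{eq:sudakov}
 \be_k(U)\le C\ell(U)/\sqrt k\qquad(k>0).
\end{equation}
The $K$-convexity constant $\kappa(X)$ is the supremum over $d$ of the norm
of the projection $f\mapsto\sum_{i\le d}g_i\E(g_if)$ on the Gaussian space
$L_2(X)$. It satisfies $\kappa(X^*)=\kappa(X)$. For $X$ of finite dimension
and $A:X\to\ell_2^d$,
\begin{equation}\label{eq:trace-duality}
 \ell(A^*)\le\kappa(X)\sup\{\tr(AU):\ell(U)\le1\}.
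\end{equation}
Indeed, $\ell(A^*)=\E\ip{A^*g}{f}$ for some $f$ of norm one in $L_2(X)$, and
this expectation is unchanged when $f$ is replaced by its projection $Ug$.

Fix $\beta>1$. Constants in the rest of this section depend only on $\beta$.

\begin{theorem}\label{thm:information}
Let $X,Y$ have dimension $d$, with $\kappa(X),\kappa(Y)\le\kappa$. Let
$S:X\to Y$ be invertible, let $1\le j\le d$, and assume
\begin{equation}\label{eq:S-decay}
 e_k(S)\le(j/k)^\beta\qquad(j\le k\le d).
\end{equation}
Then $S=S_0+FA$, where $A:X\to\ell_2^d$, $F:\ell_2^d\to Y$, and
\[
 \rank S_0\le Cj,\qquad \ell(A^*)\le C\kappa\sqrt j,\qquad
 \ell(F)\le C\kappa\sqrt j.
\]
\end{theorem}

\subsection{The experiment and its potential}

An \emph{experiment} is a pair of maps
\[
 U:\ell_2^d\to X,\qquad V:\ell_2^d\to Y^*,\qquad
 \ell(U)\le\sqrt j,\quad\ell(V)\le\sqrt j.
\]
The source is $Ug$, and its image under $S$ is queried by the $d$ columns of
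$V$. Put $M=V^*SU$. At time $t$ we observe $Z_t=tMg+W_t$, where $W$ is an
independent standard Brownian motion. The mutual information of $g$ and $Z_t$,
which is the decrease of the posterior entropy of $g$, equals
\[
 \MI(t)=\tfrac12\sum_i\log\big(1+ts_i(M)^2\big).
\]
Since $\beta>1$, we can fix $r$ with
\begin{equation}\label{eq:r}
 \frac1{1+\beta}<r<\frac12.
\end{equation}
Each increment of information after time one is charged to the potential
\[
 \Psi(M)=\int_1^\infty t^{-r/2}\,d\MI(t)=\sum_i\psi(s_i(M)),
 \qquad
 \psi(s)=\frac12\int_1^\infty\frac{s^2\,t^{-r/2}}{1+ts^2}\,dt.
\]
The function $\psi$ is bounded by $1/r$ and smooth on $(0,\infty)$.
Differentiation under the integral and the substitution $u=ts^2$ give
\[
 \psi(s)=\frac{s^r}2\int_{s^2}^\infty\frac{u^{-r/2}}{1+u}\,du,
 \qquad
 s\psi'(s)=s^r\int_{s^2}^\infty\frac{u^{-r/2}}{(1+u)^2}\,du.
\]
Therefore
\begin{align}
 0<s\psi'(s)&\le2\psi(s)\le C\min\{1,s^r\} &&(s>0),\label{eq:psi-upper}\\
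 s\psi'(s)&\ge cs^r &&(0<s\le1).\label{eq:psi-lower}
\end{align}
In particular $\Psi$ is continuous. The experiments form a compact set, so
$\Psi$ attains a maximum on it. We call a maximizer \emph{optimal}.

\subsection{The size and the rank of an optimal experiment}

\begin{lemma}\label{lem:budget}
Every experiment satisfies $\Psi(M)\le Cj$.
\end{lemma}
\begin{proof}
Let $3j\le i\le d$. By \eqref{eq:hilbert}, \eqref{eq:algebra},
\eqref{eq:sudakov} and \eqref{eq:S-decay},
\[
 s_i(M)\le2e_{i/3}(V^*)\,e_{i/3}(S)\,e_{i/3}(U)\le C(j/i)^{1+\beta}.
\]
Now \eqref{eq:psi-upper} and $r(1+\beta)>1$ give
\[
 \Psi(M)\le Cj+C\sum_{i\ge3j}(j/i)^{r(1+\beta)}\le Cj.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:invertible}
For an optimal experiment, $M$ is invertible.
\end{lemma}
\begin{proof}
In this proof the implied constants may depend on everything except
$\varepsilon$. Give $X$ and $Y^*$ auxiliary Euclidean norms, and add
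$\varepsilon$ to each singular value of $U$ and of $V$. The resulting maps are
within $O(\varepsilon)$ of $U$ and $V$, and their inverses have norm
$O(1/\varepsilon)$. After division by $1+O(\varepsilon)$ they form an
experiment. Its matrix satisfies
\[
 \norm{M_\varepsilon-M}=O(\varepsilon),\qquad
 \norm{M_\varepsilon^{-1}}=O(\varepsilon^{-2}).
\]
The nonzero singular values of $M$ move by $O(\varepsilon)$, and so does
their contribution to $\Psi$. Each zero singular value becomes at least a
positive multiple of $\varepsilon^2$. If $M$ were singular,
\eqref{eq:psi-upper} and \eqref{eq:psi-lower} would give, for some $a>0$,
\[
 \Psi(M_\varepsilon)-\Psi(M)\ge a\varepsilon^{2r}-O(\varepsilon).
\]
Since $2r<1$, this is positive for small $\varepsilon$, contradicting
optimality.
\end{proof}

\subsection{A factorization from the first variation}

Fix an optimal experiment. Composing $U$ and $V$ with orthogonal maps, we may
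assume that $M=D=\diag(s_1,\ldots,s_d)$. All $s_i$ are positive by
Lemma~\ref{lem:invertible}. Near $D$, the potential is the trace of a smooth
function of $M^*M$. Its derivative at $D$ in a direction $\Delta$ is
$\tr(\psi'(D)\Delta)$. Define
\[
 A=\psi'(D)V^*S:X\to\ell_2^d,\qquad F_1=SU\psi'(D):\ell_2^d\to Y.
\]

If $\ell(U')\le\sqrt j$, then $((1-t)U+tU',V)$ is an experiment for
$0\le t\le1$. The derivative of its potential at $t=0$ is nonpositive. By
\eqref{eq:psi-upper} and Lemma~\ref{lem:budget}, this yields
\[
 \tr(AU')\le\tr(\psi'(D)D)\le2\Psi(D)\le Cj.
\]
Varying $V$ in the same way gives $\tr(F_1^*V')\le Cj$ whenever
$\ell(V')\le\sqrt j$. Apply \eqref{eq:trace-duality} in $X$ and in $Y^*$ to
obtain
\begin{equation}\label{eq:ell-bounds}
 \ell(A^*)\le C\kappa\sqrt j,\qquad\ell(F_1)\le C\kappa\sqrt j.
\end{equation}

The maps $U$ and $V$ are invertible because $D=V^*SU$ is. Hence
\begin{equation}\label{eq:skeleton}
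 S=SUD^{-1}V^*S=F_1\diag\Big(\frac1{s_i\psi'(s_i)^2}\Big)A.
\end{equation}
Split the diagonal matrix as $\Delta_0+\Delta_1$, where $\Delta_0$ retains
the indices with $s_i>1$. There are at most $\Psi(D)/\psi(1)\le Cj$ of these.
For the other indices, \eqref{eq:psi-lower} gives
\[
 \frac1{s_i\psi'(s_i)^2}\le Cs_i^{1-2r}\le C,
\]
so $\norm{\Delta_1}\le C$. Taking $S_0=F_1\Delta_0A$ and $F=F_1\Delta_1$
proves Theorem~\ref{thm:information}.

\begin{remark}
The left inequality in \eqref{eq:r} makes the total charge independent of
$d$. The right inequality makes it profitable to observe every direction,
however faintly, and this is why \eqref{eq:skeleton} recovers all of $S$. The
two requirements are compatible exactly when $\beta>1$.
\end{remark}

\section{From arbitrary norms to \texorpdfstring{$K$}{K}-convex norms}
\label{sec:model}

When two norms are given on one vector space, $X\to X'$ denotes the identity
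map. We use two theorems of Pisier.

\begin{enumerate}
\item[(P1)] Every $d$-dimensional normed space $X$ carries a Euclidean norm,
defining a space $H$, such that, with an absolute constant,
\[
 \be_k(X\to H)\le Cd/k,\qquad\be_k(H\to X)\le Cd/k\qquad(0<k\le d).
\]
This is the existence of a regular $M$-ellipsoid; see \cite{PisierM} and
\cite[Chapter 7]{PisierBook}.
\item[(P2)] If $X$ has type $q>1$, then $\kappa(X)$ is bounded in terms of
$q$ and the type constant \cite{PisierK}.
\end{enumerate}

\begin{lemma}\label{lem:model}
Let $0<\theta<1$. Every $d$-dimensional normed space $X$ carries another
norm, defining a space $X'$, such that $\kappa(X')\le C_\theta$ and
\begin{equation}\label{eq:model}
 \max\{\be_k(X\to X'),\ \be_k(X'\to X)\}\le C_\theta(d/k)^\theta
 \qquad(0<k\le d).
\end{equation}
\end{lemma}
\begin{proof}
Constants here depend only on $\theta$. Take $H$ from (P1), put
$1/q=1-\theta/2$, and let $X'=(X,H)_{\theta,q}$ be the real interpolation
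space. For independent random signs $\epsilon_i$, the map
$(x_i)\mapsto\sum_i\epsilon_ix_i$ is a contraction from $\ell_1(X)$ to
$L_1(X)$ and from $\ell_2(H)$ to $L_2(H)$. The formula of Lions and Peetre
\cite{LP} states that $(L_1(X),L_2(H))_{\theta,q}=L_q(X')$, with constants
depending only on $\theta$, and likewise for sequence spaces. Thus $X'$ has
type $q$ with constant at most $C$, and (P2) bounds $\kappa(X')$.

The basic inequalities of real interpolation can be written as
\begin{equation}\label{eq:class-theta}
 c\,(t^\theta B_X\cap t^{\theta-1}B_H)\subset B_{X'}
 \subset C\,(t^\theta B_X+t^{\theta-1}B_H)\qquad(t>0).
\end{equation}
Let $\rho=Cd/k$ strictly exceed the entropy numbers in (P1). Then $B_X$ is a
union of at most $2^k$ sets whose difference sets lie in
$2(B_X\cap\rho B_H)$. By the left inclusion with $t=1/\rho$, each of these
sets has diameter at most $C\rho^\theta$ in $X'$. Hence
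$e_k(X\to X')\le C\rho^\theta$.

The right inclusion with $t=\rho$ reads
$B_{X'}\subset C\rho^\theta(B_X+\rho^{-1}B_H)$. At most $2^k$ translates of
$B_X$ cover $\rho^{-1}B_H$, so $e_k(X'\to X)\le C\rho^\theta$.

Finally, take polars in \eqref{eq:class-theta} and replace $t$ by $1/t$. This
gives the same inclusions for the three dual spaces. The preceding argument
therefore bounds the adjoints as well.
\end{proof}

\section{A rank reduction with a small power loss}
\label{sec:reduction}

Fix $\beta>1$. For an operator $G$ between finite-dimensional spaces and
$j>0$, let $[G]_j$ be the infimum of all $a>0$ for which there is a
factorization $G=FA$ through a Euclidean space with
\[
 \max\{\be_k(A),\be_k(F)\}\le\sqrt a\,k^{-\beta/2}\qquad(0<k\le j).
\]
This quantity is nondecreasing in $j$ and does not increase when $G$ is
composed with contractions. By \eqref{eq:algebra},
\begin{equation}\label{eq:bracket-entropy}
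 \be_k(G)\le2^\beta[G]_j\,k^{-\beta}\qquad(0<k\le j).
\end{equation}
Two factorizations $G_i=F_iA_i$ combine, through the orthogonal sum of their
Euclidean spaces, into a factorization $G_1+G_2=FA$ with
\begin{equation}\label{eq:direct-sum}
 \be_{2k}(A)\le\be_k(A_1)+\be_k(A_2),\qquad
 \be_{2k}(F)\le\be_k(F_1)+\be_k(F_2).
\end{equation}
Consequently
\begin{equation}\label{eq:quasi-triangle}
 [G_1+G_2]_j\le2^{\beta+1}\big([G_1]_j+[G_2]_j\big).
\end{equation}

\begin{proposition}\label{prop:reduction}
There is $C_0=C_0(\beta)\ge3$ with the following property. Let $\eta,a>0$ and
$1\le j\le d$. Suppose that $S$ acts between finite-dimensional spaces, has
rank at most $d$, and satisfies
\[
 e_k(S)\le ak^{-\beta}\qquad(j\le k\le d).
\]
Then $S=S_0+G$, where
\begin{equation}\label{eq:reduction}
 \rank S_0\le C_0j,\qquad [G]_j\le C_{\beta,\eta}(d/j)^\eta a.
\end{equation}
\end{proposition}
\begin{proof}
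Constants $C$ in this proof depend on $\beta$ and $\eta$. If $\rank S\le3j$,
take $G=0$. Otherwise we may decrease $d$ to $\rank S$. By
\eqref{eq:induced}, after doubling $a$ we may also assume that $S:X\to Y$ is
a bijection. Indeed, a decomposition of $\widetilde S$ gives one of $S$ on
composing with the quotient map and the inclusion.

Let $X',Y'$ be given by Lemma~\ref{lem:model} with
\[
 \theta=\min\{\eta/4,\ (\beta-1)/2,\ 1/2\},
\]
and let $S'$ be $S$ regarded as a map from $X'$ to $Y'$. For $3j\le k\le d$,
\[
 e_k(S')\le e_{k/3}(Y\to Y')\,e_{k/3}(S)\,e_{k/3}(X'\to X)
 \le\lambda(3j/k)^\beta,
\]
where $\lambda=C(d/j)^{2\theta}aj^{-\beta}$. Apply
Theorem~\ref{thm:information} to $S'/\lambda$, with $3j$ in place of $j$. We
obtain $S'=S_0+F'A'$ with
\[
 \rank S_0\le C_0j,\qquad\max\{\ell(A'^*),\ell(F')\}\le C\sqrt{\lambda j}.
\]
The rank bound in that theorem does not involve $\kappa$, so $C_0$ depends
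only on $\beta$.

Let $A$ be $A'$ regarded as a map on $X$, and let $F$ be $F'$ regarded as a
map into $Y$. For $0<k\le j$, estimates \eqref{eq:sudakov} and
\eqref{eq:model} at the index $k/2$ give
\[
 \max\{\be_k(A),\be_k(F)\}
 \le C(d/k)^\theta\sqrt{\lambda j/k}
 \le C\sqrt\lambda\,(d/j)^\theta(j/k)^{\beta/2}.
\]
The last step uses $\theta+1/2\le\beta/2$. Hence $G=FA$ satisfies
\[
 [G]_j\le C\lambda(d/j)^{2\theta}j^\beta\le C(d/j)^{4\theta}a
 \le C(d/j)^\eta a.\qedhere
\]
\end{proof}

\section{Descent in the rank and completion of the duality proof}
\label{sec:descent}

Fix $\alpha>1$. Until the end of the proof of \eqref{eq:main}, constants
depend only on $\alpha$.

\begin{proposition}\label{prop:factorization}
Let $T:X\to Y$ act between finite-dimensional spaces, let $n\ge1$, and assume
\begin{equation}\label{eq:T-decay}
 e_k(T)\le(n/k)^\alpha\qquad(k\ge n).
\end{equation}
Then $T=FA$ through a Euclidean space, with $\be_{Cn}(A)<C$ and
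$\be_{Cn}(F)<C$.
\end{proposition}
\begin{proof}
Use Section~\ref{sec:reduction} with $\beta=(1+\alpha)/2$ and
$\eta=(\alpha-\beta)/2$. For a number $R\ge2$ to be chosen, set
\[
 j_m=2nR^m,\qquad w_m=n^\alpha j_m^{\beta-\alpha},
 \qquad\text{so that}\quad w_{m+1}=R^{-2\eta}w_m.
\]
We claim that, for suitable $R$ and $\Lambda$ depending only on $\alpha$,
every integer $m\ge0$ admits a decomposition
\begin{equation}\label{eq:induction}
 T=S_m+G_m,\qquad\rank S_m\le C_0j_m,\qquad[G_m]_{j_m}\le\Lambda w_m.
\end{equation}
For large $m$ take $S_m=T$ and $G_m=0$. Suppose that \eqref{eq:induction}
holds at $m+1$, and let $j_m\le k\le C_0j_{m+1}$. Since $k/2\ge n$,
\[
 e_{k/2}(T)\le(2n/k)^\alpha\le2^\alpha w_mk^{-\beta}.
\]
Since $k/C_0\le j_{m+1}$, estimate \eqref{eq:bracket-entropy} gives
\[
 e_{k/2}(G_{m+1})\le e_{k/C_0}(G_{m+1})
 \le(2C_0)^\beta\Lambda w_{m+1}k^{-\beta}.
\]
Thus $S_{m+1}=T-G_{m+1}$ satisfies the hypothesis of
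Proposition~\ref{prop:reduction} with
\[
 j=j_m,\qquad d=C_0Rj_m,\qquad a=C(w_m+\Lambda w_{m+1}).
\]
Write the resulting decomposition as $S_{m+1}=S_m+G$, and put
$G_m=G+G_{m+1}$. Then $\rank S_m\le C_0j_m$. By \eqref{eq:reduction} and
\eqref{eq:quasi-triangle},
\begin{equation}\label{eq:recursion}
 [G_m]_{j_m}\le C_1R^\eta(w_m+\Lambda w_{m+1})
 =\big(C_1R^\eta+C_1R^{-\eta}\Lambda\big)w_m,
\end{equation}
where $C_1$ is independent of $R$ and $\Lambda$. Choose $R$ with
$C_1R^{-\eta}\le1/2$, and then $\Lambda=2C_1R^\eta$. This closes the downward
induction.

At $m=0$ we have $[G_0]_{2n}\le Cn^\beta$. Hence $G_0=F_1A_1$ through a
Euclidean space, with $\be_n(A_1),\be_n(F_1)\le C$. It follows that
\[
 d_0:=\rank S_0\le2C_0n,\qquad e_{3n}(S_0)\le e_n(T)+e_{2n}(G_0)\le C.
\]
It remains to factor $S_0$, which we may assume nonzero. Put $k=3n+d_0$. Let
$H_1$ and $H_2$ be the Euclidean structures given by (P1) on $X/\ker S_0$ and
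on $S_0X$. The four associated identity maps have $\be_k\le C$. Let
$M:H_1\to H_2$ be the map induced by $S_0$. By \eqref{eq:algebra} and
\eqref{eq:induced}, $e_{3k}(M)\le C$. Then $\be_{3k}(M)\le C$ by
\eqref{eq:hilbert}. Consequently $S_0=F_0A_0$, where
\[
 A_0:X\to X/\ker S_0\to H_1,\qquad
 F_0:H_1\xrightarrow{\ M\ }H_2\to S_0X\to Y,
\]
and both factors have $\be_{4k}\le C$. Since $k\le Cn$, combining the two
factorizations by \eqref{eq:direct-sum} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By homogeneity it suffices to prove $e_{Cn}(T^*)\le C$ when the supremum in
\eqref{eq:main} is at most $1/2$. For a finite-dimensional subspace
$X_0\subset X$, the restriction $T_0:X_0\to TX_0$ then satisfies
\eqref{eq:T-decay}. Proposition~\ref{prop:factorization} and
$T_0^*=A^*F^*$ give
\begin{equation}\label{eq:local-dual}
 e_{C_2n}(T_0^*)<C_2,
\end{equation}
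with $C_2$ independent of $X_0$.

Let $y_1^*,\ldots,y_m^*\in B_{Y^*}$ have images under $T^*$ at mutual
distances greater than $2C_2$. Choose $X_0$ to contain a unit vector
witnessing each of these finitely many inequalities. The restrictions of the
$y_i^*$ to $TX_0$ have images under $T_0^*$ at mutual distances greater than
$2C_2$. So $m\le2^{C_2n}$ by \eqref{eq:local-dual}. A maximal such family
shows that $e_{C_2n}(T^*)\le2C_2$, which proves \eqref{eq:main}. For the
inequality with $T$ and $T^*$ exchanged, apply \eqref{eq:main} to $T^*$ and
use $e_k(T)\le2e_k(T^{**})$.

Now let $0<p<1$ and choose $1<\alpha<1/p$. For integers $m\ge0$ put
\[
 a_m=2^{m/p}e_{2^m}(T),\qquad b_m=2^{m/p}e_{C_\alpha2^m}(T^*).
\]
Monotonicity of $e_k$ and \eqref{eq:main} imply
\begin{equation}\label{eq:convolution}
 b_m\le C_p\sup_{l\ge m}2^{-(1/p-\alpha)(l-m)}a_l.
\end{equation}
Summing $p$th powers gives $\sum_mb_m^p\le C_p\sum_ma_m^p$. By monotonicity
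again, and since $\norm{T^*}=e_0(T)$,
\[
 \sum_ke_k(T^*)^p\le C_p\Big(\norm{T^*}^p+\sum_mb_m^p\Big)
 \le C_p\sum_ke_k(T)^p.
\]
The opposite bound follows in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ellipsoid} for $\gamma<1$]
Let $T$ be the identity from $\R^d$ with unit ball $K$ to $\R^d$ with unit
ball $L$. Condition \eqref{eq:growth} gives \eqref{eq:T-decay} with
$\alpha=1/\gamma$. Factor $T=FA$ through a Euclidean space $H$ by
Proposition~\ref{prop:factorization}. The map $A$ is injective, so
$\cE=A^{-1}(B_H)$ is an ellipsoid, and $\cE^\circ=A^*(B_H)$.

Cover $AK$ by at most $2^{Cn}$ balls of radius $C$, and project their centers
orthogonally onto the range of $A$. This bounds $N(K,C\cE)$. The inclusion
$\cE=FA\cE\subset F(B_H)$ bounds $N(\cE,CL)$. Applying $A^*$ to a cover of
$F^*L^\circ$ by balls of radius $C$ bounds $N(L^\circ,C\cE^\circ)$. The bound
for $N(\cE^\circ,CK^\circ)$ follows from $e_{Cn}(A^*)<C$.
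\end{proof}

\begin{remark}[Why the loss must be a small power]
One application of Proposition~\ref{prop:reduction} would leave a power of
the original dimension in the estimate. In the descent, the $K$-convex norms
are chosen anew at the current rank. The errors already made gain a factor
$R^{\beta-\alpha}$ relative to the entropy of $T$ at the next index, while
the next reduction costs $R^\eta$. Thus \eqref{eq:recursion} contracts
because $\eta<\alpha-\beta$. Reaching every $\alpha>1$ requires $\eta$ to be
arbitrarily small.
\end{remark}

\begin{corollary}[Exact orders]\label{cor:orders}
Let $\alpha>1$, $\tau\in\R$, and $\omega(k)=k^{-\alpha}\log^\tau(k+1)$ for
$k\ge1$. For every operator between Banach spaces,
$e_k(T)\lesssim\omega(k)$ if and only if $e_k(T^*)\lesssim\omega(k)$. Also,
$e_k(T)\asymp\omega(k)$ if and only if $e_k(T^*)\asymp\omega(k)$.
\end{corollary}
\begin{proof}
Here constants may depend on $T$ and $\omega$. Fix
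$1<\alpha_1<\alpha_2<\alpha$. We have
$\omega(tk)\le Ct^{-\alpha_2}\omega(k)$ for $t\ge1$, and
$\omega(2k)\ge c\,\omega(k)$. Theorem~\ref{thm:main} with exponent $\alpha_1$
therefore transfers the upper bound in either direction. If
$e_k(T)\asymp\omega(k)$, use the theorem with $T,T^*$ exchanged and split the
supremum at $k=Rn$. This gives
\[
 c\,\omega(n)\le R^{\alpha_1}e_n(T^*)+CR^{\alpha_1-\alpha_2}\omega(n).
\]
For a large fixed $R$ the last term is absorbed on the left. The converse is
symmetric.
\end{proof}

\begin{remark}[Lorentz spaces and complex scalars]
Taking $\ell_q$ norms in \eqref{eq:convolution} proves the analogue of
\eqref{eq:main-lp} in every Lorentz space $\ell_{p,q}$ with $0<p<1$ and
$0<q\le\infty$. The duality statements hold for complex spaces too, since
taking real parts identifies a complex dual isometrically with the dual of
the underlying real space.
\end{remark}

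\section{Failure of the ellipsoid at exponent one}
\label{sec:endpoint}

\begin{proof}[Proof of Theorem~\ref{thm:ellipsoid} for $\gamma=1$]
Let $(\Sigma x)_l=\sum_{i\le l}x_i$ be the summation operator on $\R^d$. Take
$K=\Sigma B_{\ell_1^d}$ and $L=[-1,1]^d$. Each point of $K$ is a difference
of two nondecreasing sequences with values in $[0,1]$. Rounding both down to
multiples of $\varepsilon$ changes the difference by at most $\varepsilon$ in
each coordinate. A rounded sequence is determined by the first index, if any,
at which it reaches each of $\lfloor1/\varepsilon\rfloor$ levels. Hence
\eqref{eq:growth} holds with $\gamma=1$ and $n=2\log_2(d+1)$.

Suppose that \eqref{eq:ellipsoid} holds with $C$ independent of $d$, and
write $\cE=A^{-1}B_{\ell_2^d}$. Let $a_i$ be the columns of $A\Sigma$, and
let $b_l$ be the columns of $(A^*)^{-1}$. Then $\ip{a_i}{b_l}=\Sigma_{li}$.
Each of $\conv\{\pm a_i\}$ and $\conv\{\pm b_l\}$ is covered by at most
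$(d+1)^{2C}$ Euclidean balls of radius $C$.

Fix an integer $m>4C$. As long as possible, select a vector $a_i$ at distance
greater than $2Cm$ from the span of those already selected. The averages of
two distinct $m$-element sets of selected vectors are more than $2C$ apart,
as one sees from the last vector in their symmetric difference. For large $d$
we have $\binom{\lceil\sqrt d\rceil}{m}>(d+1)^{2C}$, so at most $\sqrt d$
vectors are selected. The same argument applies to the $b_l$.

Let $P$ be the orthogonal projection onto the complement of all vectors
selected from the two families. Then $\norm{Pa_i}_2,\norm{Pb_l}_2\le2Cm$ for
all $i,l$. The matrix with entries $\ip{Pa_i}{Pb_l}$ therefore has nuclear
norm at most $4C^2m^2d$, and it differs from $\Sigma$ by a matrix of rank at
most $2\sqrt d$. It follows that
\[
 \sum_{i>2\sqrt d}s_i(\Sigma)\le4C^2m^2d.
\]
But the singular values of the summation matrix are
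\[
 s_i(\Sigma)=\Big(2\sin\frac{(2i-1)\pi}{4d+2}\Big)^{-1}\ge\frac d{\pi i}.
\]
The sum is thus at least $c\,d\log d$, a contradiction for large $d$.
\end{proof}

\begin{remark}
This example shows that Proposition~\ref{prop:factorization} is false for
$\alpha=1$. It does not disprove \eqref{eq:main-lp} for $p\ge1$, because the
summation operator from $\ell_1^d$ to $\ell_\infty^d$ agrees with its adjoint
after the coordinates are reversed.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AMS}
S. Artstein, V. Milman and S. J. Szarek,
Duality of metric entropy,
\emph{Ann. of Math.} 159 (2004), 1313--1328.

\bibitem{AMST}
S. Artstein, V. Milman, S. Szarek and N. Tomczak-Jaegermann,
On convexified packing and entropy duality,
\emph{Geom. Funct. Anal.} 14 (2004), 1134--1141.

\bibitem{BMM}
W. Bednorz, R. Martynek and R. Meller,
Operator-norm Sudakov minoration for Gaussian chaos of order two,
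arXiv:2609.23558 (2026).

\bibitem{BPST}
J. Bourgain, A. Pajor, S. J. Szarek and N. Tomczak-Jaegermann,
On the duality problem for entropy numbers of operators,
in \emph{Geometric Aspects of Functional Analysis},
Lecture Notes in Math. 1376, Springer, 1989, 50--63.

\bibitem{FT}
T. Figiel and N. Tomczak-Jaegermann,
Projections onto Hilbertian subspaces of Banach spaces,
\emph{Israel J. Math.} 33 (1979), 155--171.

\bibitem{KM}
H. K\"onig and V. D. Milman,
On the covering numbers of convex bodies,
in \emph{Geometrical Aspects of Functional Analysis},
Lecture Notes in Math. 1267, Springer, 1987, 82--95.

\bibitem{Lewis}
D. R. Lewis,
Ellipsoids defined by Banach ideal norms,
\emph{Mathematika} 26 (1979), 18--29.

\bibitem{LP}
J.-L. Lions and J. Peetre,
Sur une classe d'espaces d'interpolation,
\emph{Publ. Math. IH\'ES} 19 (1964), 5--68.

\bibitem{EMilman}
E. Milman,
A remark on two duality relations,
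\emph{Integral Equations Operator Theory} 57 (2007), 217--228.

\bibitem{VMilman}
V. D. Milman,
Almost Euclidean quotient spaces of subspaces of a finite-dimensional normed
space, \emph{Proc. Amer. Math. Soc.} 94 (1985), 445--449.

\bibitem{OpenAI}
OpenAI,
Counterexamples to the duality conjecture for metric entropy,
preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{PT}
A. Pajor and N. Tomczak-Jaegermann,
Subspaces of small codimension of finite-dimensional Banach spaces,
\emph{Proc. Amer. Math. Soc.} 97 (1986), 637--642.

\bibitem{Pietsch}
A. Pietsch,
\emph{Theorie der Operatorenideale (Zusammenfassung)},
Friedrich-Schiller-Universit\"at Jena, 1972.

\bibitem{PisierK}
G. Pisier,
Holomorphic semi-groups and the geometry of Banach spaces,
\emph{Ann. of Math.} 115 (1982), 375--392.

\bibitem{PisierM}
G. Pisier,
A new approach to several results of V. Milman,
\emph{J. Reine Angew. Math.} 393 (1989), 115--131.

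\bibitem{PisierBook}
G. Pisier,
\emph{The Volume of Convex Bodies and Banach Space Geometry},
Cambridge University Press, 1989.

\bibitem{TJ}
N. Tomczak-Jaegermann,
Dualit\'e des nombres d'entropie pour des op\'erateurs \`a valeurs dans un
espace de Hilbert,
\emph{C. R. Acad. Sci. Paris S\'er. I Math.} 305 (1987), 299--301.

\end{thebibliography}
\end{document}
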